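\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{question}{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\H}{\mathbb H}
\newcommand{\GG}{\mathbb G}
\newcommand{\N}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathsf C}
\newcommand{\hh}{\mathfrak h}
\newcommand{\HH}{\mathfrak H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title{The Gaussian free field for the five-vertex model in polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
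\maketitle

\begin{abstract}
We determine the height fluctuations of the five-vertex model with corner weight $r>1$ in polygonal domains, and more generally whenever the liquid region has frozen boundary. They converge to the Dirichlet Gaussian free field divided by the harmonic function that appears in the trivial potential property. This proves the five-vertex analog of the Kenyon--Okounkov conjecture for lozenge tilings.
\end{abstract}

\section{Introduction}

A \emph{five-vertex configuration} is a family of vertex-disjoint paths in $\Z^2$ with north and west steps. It is recorded by its \emph{height function} $h$ on faces, which goes up by one when a path is crossed northward or eastward. The \emph{five-vertex model} gives a configuration with prescribed boundary heights a probability proportional to $r^{\#\text{corners}}$. At $r=1$ this is the uniform measure on lozenge tilings. For $r\ne1$ the paths interact.

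De Gier, Kenyon and Watson \cite{dGKW} computed the surface tension $\sigma$ and the limit shapes of the model. Kenyon and Prause \cite{KP1,KP} found that $\sigma$ has \emph{trivial potential}: $\sqrt{\det\operatorname{Hess}\sigma}=\theta^2/\pi$, where $\theta$ is harmonic on the liquid region of any limit shape. The second variation of the surface tension integral is therefore a multiple of $\int\theta^2|\nabla f|^2=\int|\nabla(\theta f)|^2$, which suggests that $\theta\,(h-\E h)$ is asymptotically a Gaussian free field.

For lozenge tilings this is the conjecture of Kenyon and Okounkov \cite{KO}. It was proved for a class of polygons by Petrov \cite{Petrov}, and recently by Huang \cite{Huang} for simply connected polygons with connected liquid region and no forced interior heights. Away from free fermions, the free field has been obtained in translation-invariant settings: for weakly interacting dimers \cite{GMT}, and for the six-vertex model at zero slope \cite{DKLM,OA}. Inside an interacting arctic curve, a free field whose stiffness depends on the position was predicted in \cite{GBDJ}.

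In this paper we prove the prediction for the five-vertex model with any $r>1$.

\paragraph{The fluctuation field.}
Take a simply connected polygon with horizontal, vertical and diagonal sides, and the usual extremal boundary heights. Theorem \ref{main} says that, as the mesh goes to zero, $h-\E h$ converges in the liquid region to the centered Gaussian field with covariance
$$\frac{\pi\,G(p,q)}{\theta(p)\theta(q)} .$$
Here $G$ is the Dirichlet Green function of the liquid region in its intrinsic complex structure. The number of sides is arbitrary, and the liquid region need not be connected. The theorem holds for any boundary conditions whose liquid region has frozen boundary. We treat only simply periodic weights, and we assume that the boundary heights are those of some configuration in the whole plane.

The proof has three main ingredients, and uses no formula specific to the domain. First we realize $h$ as a level surface of a random function $H$ on $\Z^3$ that restricts to a dimer height function on stepped surfaces. The construction uses domino shuffling \cite{EKLP}, in the form of a coupling of the two sides of a Yang--Baxter equation as in \cite{BP}. Its closest antecedent is the description, by Gavrilova and Petrov following a suggestion of Kenyon, of Grothendieck measures as cross-sections of Schur processes \cite{GP}; see also the determinant formula of \cite{dGKWZ}. Second, we deduce from Aggarwal's theorem on local statistics \cite{Agg} that the response of $H$ to a boundary edge is asymptotically harmonic. This plays the role of Miller's harmonic coupling \cite{Miller}. Third, we obtain the Dirichlet condition by comparing the model with its own translates in the presence of a Liouville potential. This avoids any analysis near the arctic curve.

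\section{Background}

\subsection{Measures and limit shapes}

Throughout, $r>1$ and $\rho=1/r$. Faces of $\Z^2$ are indexed by $p=(x,y)$. A height function is an integer function whose increments along $(1,0)$, $(0,1)$ and $(1,1)$ all lie in $\{0,1\}$. Let $h^0$ be a height function on the plane and $V$ a finite set of vertices with connected complement. A face is \emph{free} if its four corners are in $V$, and \emph{fixed} otherwise. The measure $\mu$ gives weight $r^{\#\text{corners}}$ to each height function equal to $h^0$ on the fixed faces. The number of empty vertices is determined by $h^0$, so their weight in \cite{KP} plays no role.

Fix a bounded simply connected domain $U$ with piecewise smooth boundary. We take sets $V_N$ that agree with $NU$ outside an $o(N)$-neighborhood of its boundary, and boundary data such that $h^0_N(N\,\cdot)/N$ converges locally uniformly to a function $\hh^0$. By the variational principle \cite{CKP,dGKW,LT}, $h(N\,\cdot)/N$ converges uniformly in probability to the function $\hh$ that minimizes $\int_U\sigma(\nabla\hh)$ and equals $\hh^0$ off $U$. Its gradient $(s,t)$ lies in the triangle $\N$ with vertices $(0,0),(1,0),(0,1)$.

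The \emph{liquid region} $\LL\subset U$ is the open set where $\hh$ is $C^1$ with gradient in the interior of $\N$. There $\hh$ is smooth. We use the following facts from \cite[Sections 3.2 and 4.2]{KP}. The formulas
\begin{equation}\label{slopes}
\theta=2\pi-\arg u,\qquad s\theta=\pi-\arg\frac u{u+r},\qquad t\theta=\pi-\arg(1+ru)
\end{equation}
define a diffeomorphism $u\mapsto(s,t)$ from the upper half plane $\H$ to the interior of $\N$. The Hessian of $\sigma$ at $\nabla\hh$ defines a complex structure on $\LL$, in which $u$ is holomorphic. Harmonic functions on $\LL$ always refer to this structure. In particular
$$s_1=s\theta/\pi,\qquad s_2=t\theta/\pi,\qquad s_3=(1-s-t)\theta/\pi$$
are harmonic, with values in $(0,1)$.

\subsection{Frozen boundaries}

We say that $\LL$ has \emph{frozen boundary} if $\nabla\hh(p)\to\partial\N$ as $p\in\LL$ tends to any point of $\partial\LL$, with finitely many exceptions. We say that $(U,\hh^0)$ is a \emph{polygon} if $\partial U$ consists of finitely many horizontal and vertical segments along which $\hh^0$ is constant, and segments parallel to $(1,1)$ along which $\hh^0-x$ is constant.

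\begin{proposition}\label{polygons}
In a polygon, $\LL$ has frozen boundary.
\end{proposition}

\begin{proof}
De Silva and Savin \cite[Theorem 4.1]{DSS} show that the gradient of a minimizer is continuous in the interior of its domain, once $\partial\N$ is collapsed to a point. This settles the points of $\partial\LL\cap U$.

Take a small disk centered on a side of $U$, away from the corners. Extend $\hh$ to the outer half-disk by an affine function whose slope is a vertex of $\N$. The slope along the diameter is extremal, so every competitor in the disk agrees with $\hh$ on the diameter. Hence the extension is a minimizer in the disk, and the same theorem applies at its center.
\end{proof}

\begin{lemma}\label{potential}
If $\LL$ has frozen boundary, then $\min_i s_i$ has no positive harmonic minorant on any component of $\LL$.
\end{lemma}

\begin{proof}
Let $f$ be such a minorant and $\delta>0$. On $\{f>\delta/2\}$ the slope stays in a compact subset of the interior of $\N$. So $(f-\delta)_+$, extended by zero, is a bounded subsolution of a uniformly elliptic divergence-form equation on the plane minus a finite set. Points are removable and the support is bounded, so it vanishes.
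\end{proof}

In this case $u$ is nonconstant on each component, and each component has a Green function. We normalize it by $G\sim-\frac1{2\pi}\log|\zeta-\zeta'|$ in a conformal coordinate, and set $G=0$ between different components.

\subsection{Planar dimers}\label{dimers}

Consider the dimer model on a finite planar bipartite graph, with height function $H$ prescribed on the outer face, Kasteleyn matrix $K$, and $P=K^{-1}$. The following facts are standard; see \cite{Kenyon,CEP,Sheffield}.

An edge $(w,b)$ has probability $K(b,w)P(w,b)$. Two distinct edges have covariance $-K(b,w)K(b',w')P(w,b')P(w',b)$. The kernels conditioned on the presence and on the absence of an edge $(w_0,b_0)$ differ by a multiple of $P(\cdot,b_0)P(w_0,\cdot)$.

The height function satisfies the FKG inequality and is monotone in its boundary values. This remains true if heights are prescribed on any set of faces, or if the weight is multiplied by positive functions of single heights. The two laws obtained by conditioning on an edge of the outer face can be coupled so that one height function exceeds the other by $0$ or $1$ everywhere. Any face can be taken as the outer face. So, by Azuma's inequality, a height difference along a dual path of length $\ell$ is sub-Gaussian with variance $O(\ell)$.

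The difference $D$ of two independent samples is a sum of independent signs attached to the double-dimer loops. Thus $\Cov(H(f),H(g))=\frac12\E\,n(f,g)$, where $n(f,g)$ counts the loops around both faces. In particular
\begin{equation}\label{loops}
0\le\Cov\big(H(f),H(f)-H(g)\big)\le\Var\big(H(f)-H(g)\big).
\end{equation}

We need four further properties. The first is a relative of the Harnack property of spectral curves \cite{KOS}.

\begin{lemma}\label{roots}
\begin{enumerate}
\item[(a)] The height difference between two faces is a constant plus a sum of independent Bernoulli variables.
\item[(b)] Tilting the measure by $e^{\lambda H(f)}$ multiplies $\Cov(H(f),H(g))$ by $e^{O(|\lambda|)}$, with an absolute implied constant.
\item[(c)] Let $\mathbb P_0,\mathbb P_1$ be the lower and upper laws obtained by conditioning on an edge of the outer face, and $\omega=\E_1H(f)-\E_0H(f)$. Then
$$\mathbb P_0(H(f)\le j)-\mathbb P_1(H(f)\le j)=\omega\,\nu(j),$$
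where $\nu$ is a convex combination of the $\mathbb P_0$-law of $H(f)$ and of the laws obtained from it by deleting one Bernoulli summand.
\item[(d)] If $X=\sum_f\varphi_f(H(f)-\E H(f))$ and $\sum|\varphi_f|\le1$, then $\|X\|_n\le C_n(1+\|X\|_2)$ for all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume the graph connected and one face outer. Let $Q(z)=\E z^{H(f)}$ and $n=n(f,f)$. Writing $\E_\lambda$ for the tilted double-dimer measure, we have
$$|Q(e^{\lambda+i\phi})|^2=Q(e^\lambda)^2\,\E_\lambda\cos^n\phi .$$
So $Q$ has no zeros with positive real part. Apply this to the $k$-fold cyclic cover branched at the two faces. The lifted Kasteleyn matrix needs a twist by $(-1)^{k+1}$, and Fourier decomposition shows that a zero $z$ of $Q$ gives a zero $-(-z)^k$ for the cover. Hence $\Re(-z)^k\ge0$ for all $k$, and $z$ is negative.

(b) Let $m(\lambda)$ be the tilted mean of $H(g)$. It is holomorphic for $|\Im\lambda|<\pi/2$. Evaluating $\E_\lambda[D(g)e^{i\phi D(f)}]$ gives
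$$2\Im m(\lambda+i\phi)=\tan\phi\;\frac{\E_\lambda[n(f,g)\cos^n\phi]}{\E_\lambda\cos^n\phi}.$$
So $\Im m$ is nonnegative in the upper half of the strip and zero on the real axis. Harnack's inequality gives $|m''|\le Cm'$ on the real axis.

(c) Let $Q_0,Q_1$ be the two generating functions and $R=Q_1/Q_0$. Reweight the edge, and measure $H(f)$ from the face on either side of it. By (a), $Q_0+cQ_1$ and $zQ_0+cQ_1$ have no zeros off $(-\infty,0]$, for every $c>0$. So on $\H$ both $\arg R$ and $\arg R-\arg z$ lie in $(-\pi,\pi)$. The maximum principle gives $0\le\arg R\le\pi$. Since $R>0$ on the positive axis, it follows that
$$R=az+b-\sum_i\frac{b_i}{z-z_i},\qquad a,b_i\ge0,$$
where the $z_i<0$ are zeros of $Q_0$. As $R(1)=1$,
$$\frac{Q_1-Q_0}{z-1}=aQ_0+\sum_i\frac{b_i}{1-z_i}\,\frac{Q_0}{z-z_i}.$$
Compare coefficients of $z^j$.

(d) If $H,H'$ are height functions, so are $\lfloor(H+H')/2\rfloor$ and $\lceil(H+H')/2\rceil$, and the product of the two weights is unchanged. The discrete Pr\'ekopa--Leindler inequality \cite{KL,HKS} states that if $f_1(x)f_2(y)\le f_3(\lfloor\frac{x+y}2\rfloor)f_4(\lceil\frac{x+y}2\rceil)$ for nonnegative functions on $\Z^d$, then $\sum f_1\sum f_2\le\sum f_3\sum f_4$. So $T(a)=\mathbb P(X\ge a)$ satisfies $T(a)T(b)\le T(\frac{a+b-1}2)^2$. Take $a=-2\|X\|_2$, for which $T(a)\ge3/4$, and iterate. This gives exponential tails at scale $1+\|X\|_2$. The same holds for $-X$.
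\end{proof}

\section{The five-vertex model as a level surface}

\subsection{Stepped surfaces}

Place the point of height $k$ above the face $(x,y)$ at $v\in\Z^3$, where $(x,y,k)=(v_3-v_1,v_3-v_2,v_3)$. The points above a face form a \emph{column} parallel to $\one=e_1+e_2+e_3$. A height function becomes the order ideal $I=\{k\le h(x,y)\}$. After changing $h^0$ far from $V$, we may assume that every ideal we consider is within bounded distance of the half-space $v_1+v_2+v_3\le0$.

The top points of the columns of an ideal $J$ are the vertices of a \emph{stepped surface} $S(J)$ made of unit squares. A finite set $T$ lies on some stepped surface if and only if it has no two points with $w\ge v+\one$. We can then \emph{insert} $T$ in $S(J)$, by adding to $J$ all points $\le$ a point of $T$ and removing all points $\ge$ a point of $T+\one$.

Define the ideals
$$I^+=(I+e_1)\cap(I+e_2),\qquad I^{++}=(I+e_1+e_3)\cup(I+e_2+e_3).$$
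Then $I\subset I^+\subset I^{++}\subset I+\one$. The points of $I^+\setminus I$ correspond to one of the two kinds of corner. The two kinds alternate along a path, so $\mu(I)\propto r^{2|I^+\setminus I|}$, counting in a large box.

\subsection{Dimers on a stepped surface}

Let $H$ be an integer function on a stepped surface $S$, with increments $0$ or $1$ along each $e_i$. On a square, call $H$ \emph{flat} or \emph{double} if the increment from the lowest to the highest vertex is $0$ or $2$. If it is $1$, call $H$ a \emph{turn} if the other two vertices have equal heights, and \emph{straight} otherwise. We use the following weights.
$$\begin{array}{c|cccc}
\text{directions of the square}&\text{flat}&\text{turn}&\text{straight}&\text{double}\\\hline
(1,2)&1&1&\rho&1-\rho^2\\
(2,3)\text{ or }(3,1)&1&r&r&0
\end{array}$$

This is a dimer model. Put a node on each edge $(v,i)=[v,v+e_i]$ of $S$ and at the center of each square. A square of type $(i,j)$ with lowest vertex $v$ has \emph{inputs} $(v,i),(v+e_i,j)$ and \emph{outputs} $(v,j),(v+e_j,i)$. Draw arcs from the inputs to the center and from the center to the outputs. In types $(2,3)$ and $(3,1)$, the incoming arcs have weight $r$ and the outgoing arcs weight $1$. In type $(1,2)$, the arcs at $(v,1)$ and $(v,2)$ have weight $1$ and the other two have weight $\rho$. We also add an arc $(v+e_1,2)\to(v+e_2,1)$ of weight $1-\rho^2$, which cuts off a small face.

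Split each node into a black entrance and a white exit, joined by an edge of weight $1$. The result is a planar bipartite graph $\GG_S$. Its matchings are the vertex-disjoint path systems, and its faces are the vertices of $S$ and the small faces. Summing over the heights of the small faces gives the table above.

Let $A(n,m)$ be the weight of the arc $m\to n$, with a minus sign if it joins the center of a $(3,1)$-square to an $e_1$-edge. Then $K=1-A$ is a Kasteleyn matrix. Indeed, the condition is that the signs of the arcs around a face with $m$ sources multiply to $(-1)^{m+1}$. This is clear for the small faces. In projection along $\one$, a vertex of $S$ has $2m$ acute and $3-m$ obtuse angles, so it has degree $m+3$. The directions of its edges form a closed walk on $\{1,2,3\}$. Hence the number of $(3,1)$-squares at it has the parity of $m+3$, as required.

Suppose $F$ is a function on the edges of $\Z^3$ that satisfies $KF=0$ in every square, after eliminating the center. Writing $F(v)=F(v,3)$, we find $F(v,1)=-F(v+e_1)$, $F(v,2)=F(v-e_3)$ and
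\begin{equation}\label{rec}
\rho F(v+e_1)=F(v)+F(v+e_1+e_3),\qquad \rho F(v+e_3)=F(v)+F(v+e_2+e_3).
\end{equation}
Direct substitution gives the right and left null vectors
$$\psi_\xi(v,i)=f_iz^v,\qquad \psi^*_\xi(v,i)=f_iz^{-v-e_i},$$
$$z=\Big(\frac1{\rho-\xi},\ \rho-\frac1\xi,\ \xi\Big),\qquad f=\Big(-z_1,\ \frac1\xi,\ 1\Big).$$
They satisfy $\psi_\xi(v,i)\psi^*_\xi(v,i)=c_i(\xi):=z_i'/z_i$. For $\xi\in\H$ put
$$s_i(\xi)=\frac1\pi\arg z_i,\qquad \alpha=\sum_ic_i(\xi)\,dv_i .$$
With $\xi=(ru+1)/(u+r)$, these $s_i$ are the ones defined after \eqref{slopes}. So $s_1+s_2+s_3=\theta/\pi$, and $(s_1,s_2,s_3)$ is normal to a graph of slope $(s,t)$.

\subsection{The height field}

A \emph{flip} replaces the three lower squares of a unit cube by the three upper ones, or the reverse.

\begin{lemma}\label{YB}
Fix $H$ at the six vertices shared by the two halves of a cube. Then the two halves have the same total weight. A flip does not change the entries of $K^{-1}$ at nodes outside the interiors of the two halves.
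\end{lemma}

\begin{proof}
Both halves have inputs $(e_1,2),(e_2,3),(e_3,1)$, relative to the lowest vertex, and the same three outputs. In both, the interior nodes have $\det(1-A)=1+r^2$. The values of $\psi_\xi$ at the inputs are proportional to $1$, $(\rho\xi-1)(\rho-\xi)$ and $-\xi^2$, so they span $\R^3$ as $\xi$ varies. Hence the two Schur complements agree. By Kasteleyn's theorem, each total weight is $1+r^2$ times the absolute value of a minor of the Schur complement.
\end{proof}

We couple the heights at the bottom and top of the cube, with the weights of the two halves as marginals. One of the two heights is forced, and the coupling is unique, unless the six shared heights all equal some $a$. In that case the bottom height is $a$ or $a-1$, and the top height is $a$ or $a+1$, with weights $1$ and $r^2$ in both cases. We give the pairs $(a,a+1)$, $(a-1,a)$ and $(a-1,a+1)$ the weights $1$, $1$ and $r^2-1$. In every case the top is strictly higher than the bottom.

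Given $H$ of positive weight on one surface, we extend it to a random function on $\Z^3$ by flipping upward and downward, each time sampling the new vertex from this coupling given the other seven. The result satisfies
\begin{equation}\label{lip}
\begin{gathered}
H(v+e_i)-H(v)\in\{0,1\},\qquad H(v+\one)\ge H(v)+1,\\
H(v+e_j+e_3)\le H(v)+1\quad(j=1,2).
\end{gathered}
\end{equation}

\begin{proposition}\label{level}
Let $\mu$ be a five-vertex measure with finitely many free faces, in which every fixed face shares an edge with another fixed face. Let $I_{\min},I_{\max}$ be its extreme configurations. Call $S(J)$ \emph{admissible} if $J$ agrees with $J_0=I_{\max}^+$ on the fixed columns. There is a random $H:\Z^3\to\Z$ satisfying \eqref{lip} such that:
\begin{enumerate}
\item[(i)] $I=\{H\le0\}$ has law $\mu$. The conditional law of $H$ given $I$ does not depend on $\mu$, and commutes with translations.
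\item[(ii)] On every admissible surface, $H$ is the dimer height function with deterministic values on the fixed columns.
\item[(iii)] A subset of $I_{\max}\setminus I_{\min}$ that lies on a stepped surface lies on an admissible one.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $I$ be an ideal and $I^+\subset J\subset I^{++}$. For a field satisfying \eqref{lip}, we have $\{H\le0\}=I$ if and only if
\begin{equation}\label{event}
H=1_{J\setminus I}\quad\text{on }S(J).
\end{equation}
Indeed, if $\{H\le0\}=I$, the last inequality of \eqref{lip} gives $H\le1$ on $I^{++}$, and $H(v)\ge0$ whenever $v+\one\notin I^+$. The converse follows from strict monotonicity along columns.

Adding a point of $I^{++}\setminus I^+$ to $J$ is a flip in which both the bottom and top heights are forced. So neither the weight of \eqref{event} nor the field it generates is affected by a finite change of $J$ in this range. Take $J=I^+$. Two points of $I^+\setminus I$ never differ by $e_1$ or $e_2$, so every $(1,2)$-square has weight $1$. Each point of $I^+\setminus I$ is the highest vertex of one $(2,3)$-square and one $(3,1)$-square, and all other squares of these types are flat. So \eqref{event} has weight $r^{2|I^+\setminus I|}$.

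Next, if $I$ is a configuration of $\mu$, then $J_0\subset I^{++}$ on the fixed columns. Otherwise the top point $v$ of $I$ in a fixed column has $v+\one\in I_{\max}^+\setminus I^{++}$. Then the points $v+e_1$, $v+e_2$, $v+e_1+e_3$, $v+e_2+e_3$ all lie in $I_{\max}\setminus I$. They belong to the four adjacent columns, one of which is fixed, a contradiction. Thus $J_I=J_0\cap I^{++}$ is admissible and lies between $I^+$ and $I^{++}$.

Sample the dimer model on $S(J_0)$ with the values $1_{J_0\setminus I_{\max}}$ on the fixed columns, and extend it to $\Z^3$. Any two admissible surfaces are joined by flips in free columns. By Lemma \ref{YB} and the definition of the coupling, starting from any of them gives the same field. This proves (ii). The ideal $\{H\le0\}$ has the prescribed fixed columns, and \eqref{event} with $J=J_I$ proves (i). For (iii), add to $J_{I_{\min}}$ all points below the given set.
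\end{proof}

\section{Harmonicity}

From now on $\LL$ has frozen boundary, and $H$ is the field associated with $V_N$ and $h^0_N$.

A \emph{domain} on $S$ is a finite subgraph of $\GG_S$ that has a perfect matching and whose bounded faces are faces of $\GG_S$. The fixed columns form a connected set, so the dimer model of Proposition \ref{level}(ii) lives on a domain. To \emph{reveal} an edge of the outer face is to condition on its state and delete it, together with its endpoints if it is present. This produces another domain.

\subsection{The inverse Kasteleyn matrix in a plane}

On a $(3,1)$-plane, contracting the vertices of degree two turns $\GG_S$ into the honeycomb lattice, and the model into uniform lozenge tilings. The operator $K$ becomes the first recursion in \eqref{rec}. For $\psi_\xi$, its three terms form a triangle similar to $(0,\rho,\xi)$, with angles $\pi s_3$, $\pi s_1$ and $\pi(1-s_1-s_3)$. So $\xi\in\H$ parametrizes the liquid slopes $(s_1,s_3)$. Everything in this subsection also holds on $(2,3)$-planes, with the triangle $(0,r,\xi)$ and the slope $(s_2,s_3)$.

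Let $P_\xi$ be the kernel of the ergodic Gibbs measure of this slope. In the gauge where $|\psi_\xi|=|\psi_\xi^*|=1$ we have \cite{KOS}
\begin{equation}\label{asym}
P_\xi(w,b)=\Re\frac{c\,\psi_\xi(w)\psi^*_\xi(b)}{Z(w-b)}+O(|w-b|^{-2}),
\end{equation}
where $c\ne0$ and $Z$ is the linear coordinate with $dZ=\alpha$. Up to a constant, $\psi_\xi$ is now a character $\chi$ of $\Z^2$. Its ratio at two white vertices with a common neighbor is not real. Moreover $\chi^4\not\equiv1$, since a triangle cannot have two right angles.

Consider domains $\GG_N$ with base points $v_N$ and radii $R_N\to\infty$. Call the sequence \emph{planar} if $\GG_N$ contains the disk of radius $R_N$ about $v_N$ in a $(3,1)$-plane, and
\begin{equation}\label{resc}
R_N^{-1}\big(\E H(v_N+R_N\,\cdot)-\E H(v_N)\big)
\end{equation}
converges uniformly in that disk to a smooth lozenge limit shape with liquid slopes. The heights concentrate by Azuma's inequality. Aggarwal's theorem \cite{Agg} states that, for lozenge tilings of arbitrary simply connected domains, the local statistics around vertices converging to a liquid point tend to the Gibbs measure with the slope of the limit shape at that point. We apply it conditionally on the heights around a smaller disk. Let $\xi$ be the parameter at the center. The next two lemmas are stated at $v_N$. They apply to any sequence of interior base points, so they hold uniformly on compact subsets of the rescaled disk.

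\begin{lemma}\label{kernel}
For a planar sequence, $P\to P_\xi$ on every fixed neighborhood of $v_N$.
\end{lemma}

\begin{proof}
Consider pairs $(w,b)$ at a large but fixed distance. By \eqref{asym}, two white vertices with a common neighbor cannot both be zeros of $P_\xi(\cdot,b)$, and likewise with the colors exchanged. Put $\Lambda=P/P_\xi$ where this is defined. Convergence of the edge covariances gives $\Lambda(w,b')\Lambda(w',b)\to1$ whenever $w\sim b$ and $w'\sim b'$.

If $w_1,w_2\sim b$, we can use the same $w'$ for both. So $\Lambda(w_1,b')/\Lambda(w_2,b')\to1$, and similarly in the second variable. The zeros are isolated, so such moves connect all sufficiently distant pairs where $\Lambda$ is defined. Along a subsequence, $\Lambda$ thus tends to a constant $\Lambda_0$ on these pairs.

The relation $KP=1$ determines the remaining entries from these, so they converge too. The limit $P_\infty$ satisfies $K(P_\infty-\Lambda_0P_\xi)(\cdot,b)=(1-\Lambda_0)\delta_b$, and the difference has finite support. Taking Fourier transforms shows that $\Lambda_0=1$ and that the difference is zero.
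\end{proof}

\begin{lemma}\label{tame}
For a planar sequence, let $b_0$ be any black vertex on the outer face of $\GG_N$, and $F=P(\cdot,b_0)$. There are complex numbers $a_N$ such that $F=\Re(a_N\psi_\xi)+o(|a_N|)$ on every fixed neighborhood of $v_N$, where $F$ vanishes there if $a_N=0$. The same holds for $P(w_0,\cdot)$ and $\psi_\xi^*$.
\end{lemma}

\begin{proof}
We may suppose that $F$ is nonzero at one of two white vertices $w_1,w_2$ with a common neighbor, at bounded distance from $v_N$. The restriction of $\Re(a\psi_\xi)$ to $\GG_N$ is null except on the outer face. It is therefore a combination of columns $P(\cdot,b)$ with $b$ on the outer face. So there is such a vertex $b_1$ with $\det P(w_i,b_j)\ne0$. Let $F_1,F_2$ be the basis of the span of $P(\cdot,b_0)$ and $P(\cdot,b_1)$ with $F_i(w_j)=\delta_{ij}$. It suffices to show that each $F_i$ converges to a function $\Re(a_i\psi_\xi)$.

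Delete $w_1,w_2,b_0,b_1$. A cycle of the remaining graph encloses neither $b_j$, and encloses both or neither of the $w_i$. So $K$ restricts to a Kasteleyn matrix of that graph. Its inverse is
$$P'(w,b)=P(w,b)-\sum_iF_i(w)P(w_i,b).$$
Edge probabilities lie in $[0,1]$, so the sum is bounded when $w\sim b$. Let $b$ run over the neighbors of a distant $w$, and use Lemma \ref{kernel} and \eqref{asym}. This gives $\limsup_N|F_i(w)|\le C|w|$, and the recursion bounds the remaining values. A subsequential limit of $F_i$ is a null function of at most linear growth. Its Fourier transform is supported at $\chi$ and $\bar\chi$, so it equals $\Re[(a_i+a_i'Z)\psi_\xi]$.

It remains to show that $a_i'=0$. By \eqref{asym}, $P_\xi(w_i,b)\approx\Re(\beta_i\psi^*_\xi(b)/Z)$ for distant $b$, where $\beta_1,\beta_2$ are independent over $\R$. Index the edges of one type in a box of side $\ell$ by $y$, and move the box to infinity. On it, $P_\xi-P'$ tends to
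$$M(y,y')=\Re[A\chi(y-y')]+\Re[B\chi(y+y')],$$
where $A$ and $B$ are nonzero multiples of $\sum a_i'\beta_i$ and $\sum a_i'\bar\beta_i$. The covariance matrix of these edges is positive semidefinite. Letting $\ell\to\infty$, the contributions of $P_\xi$ and of the diagonal average out. So $m(y)\overline{m(y')}M(y,y')M(y',y)$ has nonpositive mean for every character $m$. For $m=\bar\chi^2$ the mean is $|A|^2/4$, so $A=0$. For $m=1$ it is then $|B|^2/2$, so $B=0$. Hence $a_1'=a_2'=0$.
\end{proof}

\subsection{The three-dimensional limit shape}

View the graph of $\hh$ over the whole plane as a surface in $\R^3$, and call the part above $\LL$ the \emph{liquid surface}. Its normal has positive coordinates there. The difference between a point of the liquid surface and any other point of the graph has both a positive and a negative coordinate. Otherwise, by monotonicity, the segment between them would lie on the graph.

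This gives macroscopic room near a compact part of the liquid surface. Nearby vertices, after scaling by $N$, lie in $I_{\max}\setminus I_{\min}$. Small pieces of stepped surface there can be inserted by local changes. They lie on a common surface with vertices of the graph at a macroscopic distance.

Fix the admissible surface $\Sigma=S\big((\{\E H\le0\}\cup J_{I_{\min}})\cap J_0\big)$, and let $v(p)$ be its vertex above $p$. Pass to a subsequence along which $\E H(N\,\cdot)/N$ converges to a Lipschitz function $\HH$. Its zero set is the graph of $\hh$, and $\Sigma/N$ converges to it.

\begin{proposition}\label{shape}
On a neighborhood of the liquid surface there is a $C^1$ function $\xi$ with values in $\H$ such that
$$\partial_i\HH=s_i(\xi),\qquad d\xi\wedge\alpha=0 .$$
On the liquid surface, $\xi=(ru+1)/(u+r)$.
\end{proposition}

\begin{proof}
Blow up $\HH$ at a point of the liquid surface, with normal $n$. A subsequential limit $\HH_\infty$ vanishes on the plane $n^\perp$. By a diagonal argument it is itself a scaling limit of $H$.

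Take a stepped surface that passes through a given point $v$ and approximates $n^\perp$ outside a bounded region. Take also its translate by a vector $a\in n^\perp$. On both, $H$ is a dimer height function whose rescaled boundary values tend to zero. Monotonicity gives $\HH_\infty(v+a)=\HH_\infty(v)$. So $\HH_\infty$ depends only on $n\cdot v$.

By \eqref{lip}, its slope in the $(1,2)$-planes lies in the open unit square. The periodic dimer model on these planes has a strictly convex surface tension there \cite{KOS,Sheffield}. A minimizer depending on one coordinate is affine, so $\HH_\infty$ is linear. Spatial averages of the local statistics have minimal free energy for this slope, so they converge to the Gibbs measure of this slope \cite{Sheffield}. That measure charges every finite pattern.

In particular, $H(v+e_2)>H(v+e_1)$ at a positive density of points. By \eqref{lip}, at such a point the $(3,1)$-square with lowest vertex $v-e_3$ is flat. Hence $(\partial_1+\partial_3)\HH_\infty<1$, and likewise $(\partial_2+\partial_3)\HH_\infty<1$.

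Thus near the given point, the restriction of $\HH$ to each $(3,1)$- or $(2,3)$-plane is a lozenge limit shape close to an affine function with liquid slope. By Savin's flatness theorem \cite{Savin,DSS}, these restrictions are smooth with liquid slopes, with uniform estimates. They define parameters $\xi$ and $\xi'$ at each point.

Choose $F=P(\cdot,b_0)$, with $b_0$ on the outer face, that does not vanish at a given vertex $v$. By Lemma \ref{YB}, its values on the line $v+\Z e_3$ do not depend on which of the two planes we insert. By Lemma \ref{tame}, $F(v+ke_3)$ is asymptotically both $\Re(a\xi^k)$ and $\Re(a'\xi'^k)$. So $\xi=\xi'$.

The complex Burgers equation \cite{KO} in the two families of planes reads $\partial_3\log z_j=\partial_j\log z_3$ for $j=1,2$. This is $d\xi\wedge\alpha=0$. The last statement follows by comparing normals.
\end{proof}

Near a point $v^0$, the function $\zeta=\sum_i(v_i-v_i^0)c_i(\xi(v))$ has $d\zeta$ a nonzero multiple of $\alpha$, and $\xi$ is a holomorphic function of $\zeta$. It is a local coordinate on $(3,1)$-planes, since $c_1/c_3\notin\R$. It is also a local coordinate on the liquid surface, since $u\mapsto(s,t)$ is an immersion. We call a function of three variables \emph{harmonic} if it is locally a harmonic function of $\zeta$. On the liquid surface this agrees with our earlier notion, because the nonconstant function $u$ is holomorphic in both structures.

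Aggarwal's theorem now gives
\begin{equation}\label{incr}
\E H(v+e_i)-\E H(v)=s_i(\xi(v/N))+o(1)
\end{equation}
uniformly near compact parts of the liquid surface. So $\Sigma$ is close to a level set of $\HH$, or to its tangent plane, at every large scale.

\subsection{The response to a boundary edge}

Call a sequence $(\GG_N,v_N,R_N)$ \emph{spatial} if $\GG_N$ contains the part of its surface within distance $R_N$ of $v_N$, and the following holds. The function \eqref{resc}, for the field obtained by flips, converges uniformly on a three-dimensional ball to a rescaled copy of $\HH$ near a point of the liquid surface, or to its linearization there. The rescaled surface converges to the corresponding level set. In a smaller ball every $(3,1)$-plane can then be inserted, giving planar sequences.

\begin{proposition}\label{response}
Take a planar or spatial sequence, and an edge on the outer face of each $\GG_N$. Let $\omega_N\ge0$ be the difference of the means of $H$ under the upper and lower conditional laws. There is $c>0$ such that on the disk, respectively the ball, of radius $cR_N$, either $\omega_N\equiv0$ or the rescaled functions $\omega_N/\omega_N(v_N)$ are bounded above and below. In the second case they have uniformly convergent subsequences, and every limit is harmonic.

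In the planar case, let $\delta P$ be the difference of the two kernels. Along a further subsequence there is $\beta\in L^2$ such that, for each fixed offset $a$, the function $R_N\,\delta P(y+a,y)/\omega_N(v_N)$ converges weakly to $\Re[\beta\,\psi_\xi(y+a)\psi^*_\xi(y)]$.
\end{proposition}

\begin{proof}
Let $F$ and $F^*$ be the column and row of $P$ at the endpoints of the edge. By Lemma \ref{YB} they are defined on all edges in the ball, where they are null vectors. After scaling one of them,
$$\omega(v+e_i)-\omega(v)=F(v,i)F^*(v,i).$$
Lemma \ref{tame} describes $F$ in each $(3,1)$-plane, and the second recursion in \eqref{rec} relates consecutive planes. So $F=\Re(a\psi_\xi)+o(|a\psi_\xi|)$ on every fixed three-dimensional neighborhood, and similarly for $F^*$ with a coefficient $a^*$. By a diagonal argument this holds uniformly on neighborhoods of size $10\ell_N$, for some $\ell_N\to\infty$ with $\ell_N=o(R_N)$.

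The translate $F(\cdot+e_3)$ is also a null vector. So in each plane there is a function $\omega'$ with increments $F(v+e_3,i)F^*(v,i)$. Mollify $\omega$ and $\omega'$ within each plane at scale $\ell_N$. The terms containing $\psi_\xi\overline{\psi^*_\xi}$ oscillate and average out. With $\beta=aa^*/2$, the mollified functions satisfy
\begin{equation}\label{beltrami}
d\bar\omega=\Re(\beta\alpha)+o(|\beta|),\qquad d\bar\omega'=\Re(\beta\xi\alpha)+o(|\beta|).
\end{equation}
The first equation also holds for differences in the direction $e_2$.

Let $\xi_0$ be the value of $\xi$ at the center, and $\Phi=\bar\omega'-\overline{\xi_0}\,\bar\omega$. In each plane,
$$2\,d\Phi=(\xi-\overline{\xi_0})\beta\alpha+\overline{(\xi-\xi_0)\beta\alpha}+o(|\beta|).$$
So $\Phi$ is quasiregular with bounded dilatation in a small disk, and $\Im\Phi=\bar\omega\Im\xi_0\ge0$. By the Stoilow factorization \cite{AIM}, $\bar\omega$ satisfies Harnack's inequality. Moreover the H\"older seminorm of the rescaled $\Phi$ and the $L^2$ norm of its gradient are bounded by a constant times $\bar\omega$ at the center. As $\Phi$ is nearly affine at scale $\ell_N$, the H\"older bound gives $\ell_N|\beta|=o(\bar\omega)$. Hence $\omega=(1+o(1))\bar\omega$.

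The $L^2$ bound on $\beta$ shows that, from one plane to the next, $\bar\omega$ changes by $O(\bar\omega/R_N)$ in mean square. So the functions in different planes are comparable, by Gronwall's inequality, and they are equicontinuous in all three variables.

In the limit, \eqref{beltrami} holds weakly with no error and with $\beta\in L^2$. So the limit $\omega$ is a function of $\zeta$. In a plane, write $\beta\alpha=g\,d\zeta$. Both $\Re(g\,d\zeta)$ and $\Re(g\xi\,d\zeta)$ are closed, and $\xi$ is holomorphic. So $\bar\partial g$ and $\xi\bar\partial g$ are both real, which forces $\bar\partial g=0$. Thus $\omega$ is harmonic. The statement about $\delta P$ follows from the same averaging.
\end{proof}

\subsection{Exploration}\label{explore}

Write $\CC(v,g)=\Cov(H(v),H(g))$. Let $v$ be within $o(N)$ of $\Sigma$, above a compact subset of $N\LL$, and let $R$ be large but at most a small multiple of $N$. Take an admissible surface that near $v$ is a translate of $\Sigma$ or a $(3,1)$-plane. Reveal edges of the outer face one at a time, never entering the disk of radius $R$ about $v$.

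Let $\Delta_\tau$ be the conditional variance of the edge revealed at step $\tau$. Let $\delta_\tau X$ be the difference of the conditional means of $X$ under the upper and lower outcomes, and put $\omega_\tau=\delta_\tau H\in[0,1]$. Over any stretch of steps, the increments $m(X)$ and $m(Y)$ of the conditional means satisfy
\begin{equation}\label{mart}
\E\,m(X)m(Y)=\E\sum_\tau\Delta_\tau\,\delta_\tau X\,\delta_\tau Y .
\end{equation}

Call a history \emph{good} if the conditional means of all height differences near $v$ are within $R^{2/3}$ of their unconditional values. By Azuma's and Jensen's inequalities, a history is bad with probability at most $e^{-R^{1/4}}$. By \eqref{incr}, any sequence of good histories has a planar or spatial subsequence. So Proposition \ref{response} applies uniformly to the $\omega_\tau$ for good histories. Over a stretch whose length is polynomial in $R$, bad histories contribute a negligible amount to \eqref{mart}. We draw two conclusions.

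\begin{enumerate}
\item[(A)] Let $R\asymp N$, and let $g$ be on the surface outside the disk. Then $1+\CC(g,\cdot)$ satisfies Harnack's inequality near $v$. After normalization it has uniformly convergent subsequences, with harmonic limits.
\item[(B)] For $g$ within $cR$ of $v$, we have $\E\,m(H(v))^2\le C\,\E\,m(H(v))m(H(g))+1$.
\end{enumerate}

For (A), reveal everything outside the disk. Then \eqref{mart} expresses $\CC(g,\cdot)$ as a positive combination of the $\omega_\tau$. Statement (B) is Harnack's inequality inside \eqref{mart}.

\section{Fluctuations}

We can now state and prove the main result.

\begin{theorem}\label{main}
Let $r>1$, and suppose that $\LL$ has frozen boundary, as it does when $(U,\hh^0)$ is a polygon. For every smooth $\varphi$ with compact support in $\LL$,
$$\frac1{N^2}\sum_p\varphi(p/N)\,\theta(p/N)\,\big(h(p)-\E h(p)\big)$$
converges in law to a centered Gaussian variable with variance
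$$\pi\iint\varphi(p)\varphi(q)\,G(p,q)\,dp\,dq .$$
\end{theorem}

The limit is unique, so we pass to subsequences freely. We first study
$$X(\varphi)=N^{-2}\sum_p\varphi(p/N)\big(H(v(p))-\E H(v(p))\big),$$
and return to $h$ at the end.

Fix a component $\LL_0$ of $\LL$ and two distinct points in it. Let $c_N$ be $1$ plus the covariance of $H$ at the corresponding vertices of $\Sigma$. Then $c_N=O(N)$, and we may assume $c_N\to c_\infty\in[1,\infty]$. By (A) and a Harnack chain, $\CC/c_N$ converges locally uniformly on pairs of distinct points of $\LL_0$. The limit $\Gamma$ is nonnegative, symmetric, and harmonic in each variable. It is unchanged if $\Sigma$ is translated by $o(N)$.

\subsection{A logarithmic bound}

\begin{lemma}\label{logbound}
For $v,g$ on $\Sigma$, or on a translate of it by $o(N)$, above a compact subset of $N\LL_0$,
$$\CC(v,g)\le C\Big(c_N+\log_+\frac N{1+|v-g|}\Big).$$
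\end{lemma}

\begin{proof}
Condition on the heights along the boundary of a square of side $2R$ centered at $v$ in a $(3,1)$-plane. Write $H(i,j)=H(v+ie_1+je_3)$. Let $A_i$ be the sum of the heights in row $i$ of the square, and $x_k^i$ the first $j$ with $H(i,j)\ge k$. We use the row resampling of Luby, Randall and Sinclair \cite{LRS}.

Given the other rows, the jumps $x^i_k$ are independent and uniform in the intervals
$$\big[\max(x_k^{i+1},x_{k-1}^{i-1}+1),\ \min(x_k^{i-1},x_{k+1}^{i+1}-1)\big],$$
intersected with the row. The numbers $x_k^{i+1}$ and $x_{k-1}^{i-1}+1$ enter only through their maximum and their minimum, each in one endpoint. So raising one height in row $i\pm1$ raises $\E[A_i\mid\text{other rows}]$ by at most $1/2$. Therefore
$$\tfrac12(A_{i-1}+A_{i+1})-\E[A_i\mid\text{other rows}]$$
is an increasing function of $H$.

The covariance of $H(v)$ and $A_i$ given the other rows is zero unless $i=0$. For $i=0$ it is at most the length of the interval containing $v$. Row $1$ is constant along that interval, so the expected length is bounded, by \eqref{incr} and Azuma's inequality. Put $a(i)=\E\Cov(H(v),A_i\mid\text{boundary})$. The FKG inequality gives
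$$a(i)\le\tfrac12\big(a(i-1)+a(i+1)\big)+C\delta_{i,0},\qquad a(\pm R)=0 .$$
Hence $a(i)\le CR$. So the expected conditional covariance of $H(v)$ and $H(g)$ is bounded on average over $g$ in the square.

Now explore from this square to the concentric square of half the size. By FKG, $\E\,m(H(v))m(H(g))$ is at most the expected conditional covariance just bounded. Averaging (B) over $g$, we see that the conditional mean of $H(v)$ gains variance $O(1)$. The exploration up to a square of side $\eps N$ contributes $O(c_N)$, by (B) with $g$ near the curve where the plane meets $\Sigma$. Summing over scales, the conditional mean of $H(v)$ given the outside of a square of side $R$ has variance at most $C(c_N+\log(N/R))$.

Finally, squares of side $c|v-g|$ about $v$ and $g$ lie on a common admissible surface. The two heights are conditionally independent given the outside of both squares. Apply the Cauchy--Schwarz inequality.
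\end{proof}

\subsection{The singularity of the covariance}

Since $\Gamma(p,\cdot)$ is nonnegative and harmonic off $p$, it equals $2\pi\kappa\,G(p,\cdot)+\Gamma_0(p,\cdot)$. Here $\kappa\ge0$, and $\Gamma_0(p,\cdot)\ge0$ is harmonic on all of $\LL_0$.

\begin{lemma}\label{flux}
At every $p$ we have $\kappa=1/(2\pi^2c_\infty)$.
\end{lemma}

\begin{proof}
Insert a macroscopic piece of the $(3,1)$-plane through the vertex $v$ of $\Sigma$ above $Np$. By (A), $\CC(v,\cdot)/c_N$ converges in the punctured plane to a nonnegative harmonic function. It agrees with $\Gamma(p,\cdot)$ along the curve where the plane meets the liquid surface. So it is $-\kappa\log|Z|+O(1)$ near $v$.

Use the gauge in which the black vertex $y\in\Z^2$ is joined with weight $1$ to the white vertices $y$, $y+(1,0)$ and $y+(0,1)$. In it $\psi_\xi$ is a multiple of $\eta_1^{y_1}\eta_2^{y_2}$, where $1+\eta_1+\eta_2=0$. Conjugating if necessary, take $\Im\eta_1>0$. Up to sign and a constant, $H(v)$ counts the edges of the third type on a cut that starts along the half-row $y^0+(j,0)$, $j\ge0$. Give these edges the weight $k(y)=e^\lambda$, and put $k(y)=1$ elsewhere. Define
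$$P_0(y)=P(y,y),\qquad q(y)=k(y)P\big(y+(-1,1),y\big).$$
Subtract the entries of $KP=1$ and $PK=1$ at $(y-(1,0),y)$. In terms of backward differences,
$$\nabla_1P_0+\nabla_2q=(1-e^{-\lambda})\,q(y^0)\,\delta_{y^0}.$$
Differentiate at $\lambda=0$. By Lemma \ref{kernel}, $q(y^0)$ tends to the corresponding entry of the sine kernel, so
\begin{equation}\label{ward}
\nabla_1\dot P_0+\nabla_2\dot q=\Big(\frac1\pi\Im\frac1{\eta_1}+o(1)\Big)\delta_{y^0}.
\end{equation}

Here $\dot P_0$ is the covariance of the height at $v$ with an edge. We claim that $\dot q$ is also a covariance, up to a negligible error. The two vertices in $q(y)$ are opposite on a hexagon. Add the diagonal between them as an edge of weight $1$. Then $-q(y)$ is the weight of the matchings that use the diagonal, divided by the weight of those that do not.

Explore the outside of a small macroscopic disk around $y$ that avoids $v$. Let $q_\tau$ be the value of $q$ in the domain at step $\tau$, and $q_*$ its final value. Let $\mathcal E$ be the event that the heights around the disk are within $N^{3/4}$ of their means. The model with the diagonal is a planar dimer model, and its mean heights differ by $O(1)$ from those of the model without it. So after a good history, its matchings outside $\mathcal E$ have negligible weight.

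On $\mathcal E$, boundary heights that extend to the disk with the diagonal also extend without it. Indeed, the Lipschitz inequalities for extension hold along paths avoiding the hexagon, and hold with macroscopic room along paths through it. Grouping the matchings by their restriction outside the disk, we get, up to negligible errors,
$$q_\tau=\E[q_*1_{\mathcal E}\mid\text{history}],\qquad \dot q=\Cov(H(v),q_*1_{\mathcal E}),$$
with the sign of $H$ chosen as above. Also $q_*1_{\mathcal E}$ is bounded, by Lemma \ref{kernel}.

We may therefore apply \eqref{mart} and the last part of Proposition \ref{response}. Away from $v$, the function $N\dot P_0/c_N$ converges weakly to $\Re\beta$, and $N\dot q/c_N$ to $\Re(\beta\eta_2/\eta_1)$, for a single function $\beta$. For the other two edge types the limits are $\Re(\beta\eta_1)$ and $\Re(\beta\eta_2)$. So the differential of the limiting covariance is $\Re(\beta\,dZ)$, where we normalize $dZ=-\eta_2\,dy_1+\eta_1\,dy_2$. Thus $\beta\sim-\kappa/Z$ at $v$, and $Z$ is positively oriented.

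By \eqref{ward}, the closed form $\Re(\beta\,dZ/\eta_1)$ has period $\Im(1/\eta_1)/(\pi c_\infty)$ around $v$. Computing on a small circle, this period is $2\pi\kappa\Im(1/\eta_1)$.
\end{proof}

So $\Gamma=G/(\pi c_\infty)+\Gamma_0$, where $\Gamma_0\ge0$ is harmonic in both variables.

\subsection{The boundary condition}

Let $B$ be a subset of $\Sigma$, or of a translate by $o(N)$, above a compact subset of $N\LL$. Let $Y$ be an increasing function of $H|_B$, and $W$ a sum of functions of single heights in $B$. Put $\langle Y\rangle=\E[Ye^{-W}]/\E e^{-W}$.

\begin{lemma}\label{shift}
Replacing $H$ by $H(\cdot+e_i)$ in both $Y$ and $W$ does not decrease $\langle Y\rangle$.
\end{lemma}

\begin{proof}
The field $H(\cdot+e_i)$ belongs to the law $\mu'$ of $I-e_i$. We pass from $\mu$ to $\mu'$ through measures whose boundary data are within $O(1)$ of the original data.

For any such measure, let $T\subset I_{\max}\setminus I_{\min}$ lie on a stepped surface, in columns within bounded distance of the fixed ones. By Proposition \ref{level}(iii), $B\cup T$ lies on an admissible surface. So by FKG for the tilted dimer measure, conditioning on $T\cap I=\emptyset$ increases $\langle Y\rangle$, and conditioning on $T\subset I$ decreases it. By Proposition \ref{level}(i), the conditioned field is the field of the conditioned five-vertex measure.

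Let $\mathcal F$ be the set of columns fixed for $\mu$ or for $\mu'$. It is a union of $2\times2$ blocks. Conditioning $\mu$ to equal $I_{\min}$ on $\mathcal F$ increases $\langle Y\rangle$. Conditioning $\mu'$ to equal $I_{\max}-e_i$ on $\mathcal F$ decreases it. On $\mathcal F$ we have $I_{\max}-e_i\subset I_{\min}$, since on each of these columns $I_{\max}=I_{\min}$ or $I_{\max}-e_i=I_{\min}-e_i$.

So we can go from the first boundary condition to the second, within a large box, by removing points one at a time. To remove a point $v$, free its column. The hypothesis of Proposition \ref{level} still holds, and the column has only two states. The two boundary conditions are the events $v\in I$ and $v\notin I$. So each removal increases $\langle Y\rangle$.
\end{proof}

\begin{proposition}\label{cov}
We have $c_\infty<\infty$, and $\CC\to G/\pi$ locally uniformly on pairs of distinct points of $\LL_0$.
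\end{proposition}

\begin{proof}
Fix $o\in\LL_0$ and exhaust $\LL_0$ by smooth domains. Take the harmonic measure from $o$ of the boundary of the $m$th domain. Smooth it by radial averaging in conformal coordinates, to get a probability density $\varphi^m$. Then $\int\varphi^mf=f(o)$ for $f$ harmonic on $\LL_0$. By superharmonicity and Lemma \ref{potential},
\begin{equation}\label{phim}
\int\varphi^m\min_is_i\to0,\qquad \iint\varphi^m\varphi^m\,G\to0 .
\end{equation}
Write $\varphi^m=\varphi_1+\varphi_2+\varphi_3$, with the $\varphi_i\ge0$ continuous and $\sum\varphi_is_i\le2\varphi^m\min s_i$. Fix a smooth probability density $\varphi^0$ with compact support in $\LL_0$. We write $\Gamma(\varphi,\varphi')$ for $\iint\varphi\varphi'\,\Gamma$.

Let $\gamma_0$ be small. Put $\gamma=\gamma_0c_N^{-1/2}$ and $k=\lceil1/\gamma\rceil=o(N)$, and define
$$M(v)=\frac{e^{\gamma H(v)}}{\E e^{\gamma H(v)}},\qquad W=N^{-2}\sum_p\varphi^0(p/N)M(v(p)),\qquad Y=c_N^{-1/2}X(\varphi_i).$$
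By Lemma \ref{roots}(b),
$$\Cov(H(g),M(v))=\gamma(1+O(\gamma))\,\CC(v,g),\qquad \E M(v)M(g)\le e^{C\gamma^2\CC(v,g)}.$$
Lemma \ref{logbound} then gives $\Var W=O(\gamma_0^2)$. By Lemma \ref{roots}(d), $\limsup_N\|Y\|_4$ is bounded independently of $m$, because $\Gamma(\varphi^m,\varphi^m)\to\Gamma_0(o,o)$.

Since $W\ge0$ and $\E W$ is bounded, we have $e^{-(W-\E W)}=1-(W-\E W)+O(|W-\E W|^{3/2})$. H\"older's inequality gives, as $N\to\infty$,
\begin{equation}\label{expand}
\langle Y\rangle=\E Y-\gamma_0\Gamma(\varphi_i,\varphi^0)+O(\gamma_0^{3/2})+o(1).
\end{equation}
The implied constant does not depend on $m$.

Now replace $H$ by $H(\cdot+ke_i)$. By \eqref{incr}, the mean of $Y$ goes up by at most $\frac2{\gamma_0}\int\varphi_is_i+o(1)$. In $W$, the term $M(v)$ becomes $a_vM(v+ke_i)$, where
$$a_v=\E e^{\gamma H(v+ke_i)}/\E e^{\gamma H(v)}\le e^2 .$$
Let $\E_\gamma$ denote the measure tilted by $e^{\gamma H(v)}$. By Jensen's inequality, \eqref{loops} and Azuma's inequality,
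$$\log a_v\ge\gamma\,\E_\gamma[H(v+ke_i)-H(v)]\ge\gamma k\,(s_i-C\gamma-o(1)).$$
So $a_v\ge1+c$, with $c>0$ depending only on the support of $\varphi^0$.

The computation \eqref{expand} applies on the translated surface, with the covariance term multiplied by at least $1+c$. Lemma \ref{shift}, applied $k$ times, gives
$$c\gamma_0\,\Gamma(\varphi_i,\varphi^0)\le\frac2{\gamma_0}\int\varphi_is_i+C\gamma_0^{3/2}.$$
Sum over $i$ and let $m\to\infty$. By \eqref{phim}, $\int\varphi^0\,\Gamma_0(o,\cdot)\le C\gamma_0^{1/2}$. Letting $\gamma_0\to0$ gives $\Gamma_0=0$.

If $c_\infty$ were infinite, then $\Gamma$ would vanish, although it would equal $1$ at the pair of points defining $c_N$. So $c_\infty<\infty$, and $\CC\to c_\infty\Gamma=G/\pi$.
\end{proof}

\subsection{Gaussianity}

By Lemmas \ref{logbound} and \ref{roots}(d), all moments of $X(\varphi)$ are bounded. Let $\mathsf X$ be a subsequential limit of $X$, jointly over all components of $\LL$. It inherits positive association from FKG. Its moments are bounded by $\|\mathsf X(\varphi)\|_n\le C_n(\|\varphi\|_1+\|\mathsf X(\varphi)\|_2)$.

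\begin{proposition}\label{gauss}
The field $\mathsf X$ is centered Gaussian with covariance $G/\pi$.
\end{proposition}

\begin{proof}
Let $\varphi$ be supported in a small disk and annihilate harmonic functions. Explore the outside of a larger concentric disk. By Proposition \ref{response}, $\delta_\tau X(\varphi)=o(\omega_\tau(v))$ for good histories, where $v$ is the center. By \eqref{mart} and (B), the conditional mean of $X(\varphi)$ tends to $0$ in $L^2$. So, away from the diagonals, the $n$-point function $G_n$ of $\mathsf X$ is harmonic in each variable, and in particular smooth. It can be computed as $\E\prod_j\mathsf X_{\eps_j}(p_j)$, where $\mathsf X_\eps$ is a radial average of radius $\eps$ in a conformal coordinate.

Let $p_1\to p_2$ with the other points fixed, and average about $p_1$ and $p_2$ at a scale $\eps\asymp|p_1-p_2|$. These two averages, divided by $\sqrt{\log(1/\eps)}$, have bounded moments. Their covariances with the other averages tend to zero. Associated random vectors with zero cross-covariances are independent \cite{Newman}. Hence
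$$G_n=\pi^{-1}G(p_1,p_2)\,G_{n-2}(p_3,\dots,p_n)+o(\log(1/\eps)).$$
It follows that
$$G_n-\pi^{-1}\sum_{j\ge2}G(p_1,p_j)\,G_{n-2}\big((p_l)_{l\ne1,j}\big)$$
has removable singularities in $p_1$. So it equals its average against $\varphi^m$, constructed from $o=p_1$. This average tends to zero, since $\|\mathsf X(\varphi^m)\|_2\to0$ by \eqref{phim}. Thus Wick's formula holds off the diagonals.

Finally, split $\varphi$ by a partition of unity at scale $\eps$. By H\"older's inequality, the terms of $\E\mathsf X(\varphi)^n$ that involve two neighboring pieces contribute $O(\eps^2\log^{n/2}(1/\eps))$. So $\mathsf X(\varphi)$ has Gaussian moments.
\end{proof}

\subsection{Return to the five-vertex model}

\begin{proof}[Proof of Theorem \ref{main}]
Write $v=v(p)$ and $H_k=H(v+k\one)$. Each $H_k$ with $|k|\le N^{1/10}$ is a Bernoulli sum with variance $O(\log N)$. So, except with superpolynomially small probability, $h(p)$ equals a deterministic number plus
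$$\hat h(p)=\sum_{|k|\le N^{1/10}}1_{\{H_k\le0\}}.$$
Put $\mathsf R(p)=\theta(p/N)\hat h(p)/\pi+H(v(p))$. By Proposition \ref{gauss}, it suffices to show that $N^{-2}\sum_p\varphi(p/N)\mathsf R(p)$ has variance tending to zero.

Pairs with $|p-p'|\le N^{1/2}$ contribute $O(N^{-4/5})$. For the other pairs, explore $\Sigma$ outside two disks of radius $c|p-p'|$ about $p$ and $p'$. At the end, $\mathsf R(p)$ and $\mathsf R(p')$ are conditionally independent. Add to the definition of a good history that the conditional second moments of $H(v(p))$ and $H(v(p'))$ are at most $N^{1/10}$. This fails with superpolynomially small probability.

By Lemma \ref{roots}(c) and Proposition \ref{response}, for good histories
$$\delta_\tau\hat h(p)=-\sum_k\omega_\tau(v+k\one)\,\nu_k=-(1+o(1))\,\omega_\tau(v)\sum_k\nu_k .$$
Here $\nu_k$ is an average of the probabilities that $H_k$, possibly with one Bernoulli summand deleted, equals $0$ under the lower conditional law.

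We claim that $\sum_k\nu_k\to\pi/\theta$. Let $m_k$ and $\varsigma_k^2$ be the mean and variance of $H_k$ under that law. Deleting a summand changes each by at most $1$. Aggarwal's theorem gives $m_{k+1}-m_k=\theta/\pi+o(1)$. Azuma's inequality along the three axes gives $|\varsigma_k-\varsigma_l|\le C|k-l|^{1/2}$. Also $\varsigma_k\to\infty$, because two independent samples of a liquid Gibbs measure have infinitely many loops around a face \cite{KOS}.

Choose $k_0$ with $|m_{k_0}|\le2$, and put $\varsigma=\varsigma_{k_0}=O(N^{1/20})$. For $|k-k_0|\le L\varsigma$, the local limit theorem for Bernoulli sums gives
$$\nu_k=(2\pi\varsigma^2)^{-1/2}e^{-m_k^2/2\varsigma^2}+o(1/\varsigma).$$
For the other $k$, unimodality and Chebyshev's inequality give $\nu_k\le C\varsigma_k^2/|m_k|^3$. These terms sum to $O(L^{-2})+o(1)$. Letting $L\to\infty$ proves the claim.

So $\delta_\tau\mathsf R(p)=o(\omega_\tau(v(p)))$, and likewise at $p'$. By \eqref{mart},
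$$\Cov(\mathsf R(p),\mathsf R(p'))=o\big(1+\CC(v(p),v(p'))\big).$$
The average of $\CC$ is bounded, by Lemma \ref{logbound} and the Cauchy--Schwarz inequality between different components. Therefore the variable in the theorem is $-\pi X(\varphi)+o(1)$ in $L^2$, and its limiting variance is $\pi^2\iint\varphi\varphi\,G/\pi$.
\end{proof}

\section{Open questions}

\begin{question}
Does Theorem \ref{main} hold when the liquid region reaches $\partial U$ with a nondegenerate slope? Our comparison with translates gives no information at such points.
\end{question}

\begin{question}
Does it hold in the repulsive region for $r<1$, with $\theta=\arg u$? The weight $1-\rho^2$ is then negative, so our construction of $H$ fails.
\end{question}

\begin{question}
Does it hold for the periodic genus-zero weights of \cite{KP} in the large $r$ case? Our method would require an analog of Aggarwal's theorem for periodically weighted lozenge tilings.
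\end{question}

\begin{thebibliography}{99}
\bibitem{Agg} A. Aggarwal, Universality for lozenge tiling local statistics, \emph{Ann. of Math.} 198 (2023).
\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton Univ. Press, 2009.
\bibitem{BP} A. Bufetov and L. Petrov, Yang--Baxter field for spin Hall--Littlewood symmetric functions, \emph{Forum Math. Sigma} 7 (2019).
\bibitem{CEP} H. Cohn, N. Elkies and J. Propp, Local statistics for random domino tilings of the Aztec diamond, \emph{Duke Math. J.} 85 (1996).
\bibitem{CKP} H. Cohn, R. Kenyon and J. Propp, A variational principle for domino tilings, \emph{J. Amer. Math. Soc.} 14 (2001).
\bibitem{dGKW} J. de Gier, R. Kenyon and S. Watson, Limit shapes for the asymmetric five vertex model, \emph{Comm. Math. Phys.} 385 (2021).
\bibitem{dGKWZ} J. de Gier, R. Kenyon, M. Wheeler and Y. Zhou, The five vertex model on a rectangle, arXiv:2606.22004.
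\bibitem{DSS} D. De Silva and O. Savin, Minimizers of convex functionals arising in random surfaces, \emph{Duke Math. J.} 151 (2010).
\bibitem{DKLM} H. Duminil-Copin, K. Kozlowski, P. Lammers and I. Manolescu, Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$, arXiv:2603.06268.
\bibitem{EKLP} N. Elkies, G. Kuperberg, M. Larsen and J. Propp, Alternating-sign matrices and domino tilings, \emph{J. Algebraic Combin.} 1 (1992).
\bibitem{GP} S. Gavrilova and L. Petrov, Tilted biorthogonal ensembles, Grothendieck random partitions, and determinantal tests, arXiv:2305.17747.
\bibitem{GMT} A. Giuliani, V. Mastropietro and F. Toninelli, Height fluctuations in interacting dimers, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 53 (2017).
\bibitem{GBDJ} E. Granet, L. Budzynski, J. Dubail and J. Jacobsen, Inhomogeneous Gaussian free field inside the interacting arctic curve, arXiv:1807.07927.
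\bibitem{HKS} D. Halikias, B. Klartag and B. Slomka, Discrete variants of Brunn--Minkowski type inequalities, arXiv:1911.04392.
\bibitem{Huang} J. Huang, Height fluctuation for lozenge tilings of polygons, arXiv:2609.04789.
\bibitem{Kenyon} R. Kenyon, Lectures on dimers, arXiv:0910.3129.
\bibitem{KO} R. Kenyon and A. Okounkov, Limit shapes and the complex Burgers equation, \emph{Acta Math.} 199 (2007).
\bibitem{KOS} R. Kenyon, A. Okounkov and S. Sheffield, Dimers and amoebae, \emph{Ann. of Math.} 163 (2006).
\bibitem{KP1} R. Kenyon and I. Prause, Gradient variational problems in $\R^2$, \emph{Duke Math. J.} 171 (2022).
\bibitem{KP} R. Kenyon and I. Prause, The genus-zero five-vertex model, arXiv:2101.04195.
\bibitem{KL} B. Klartag and J. Lehec, Poisson processes and a log-concave Bernstein theorem, arXiv:1802.04176.
\bibitem{LT} P. Lammers and M. Tassy, Macroscopic behavior of Lipschitz random surfaces, \emph{Probab. Math. Phys.} 5 (2024).
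\bibitem{LRS} M. Luby, D. Randall and A. Sinclair, Markov chain algorithms for planar lattice structures, \emph{SIAM J. Comput.} 31 (2001).
\bibitem{Miller} J. Miller, Fluctuations for the Ginzburg--Landau $\nabla\phi$ interface model on a bounded domain, \emph{Comm. Math. Phys.} 308 (2011).
\bibitem{Newman} C. Newman, Asymptotic independence and limit theorems for positively and negatively dependent random variables, in \emph{Inequalities in statistics and probability}, IMS, 1984.
\bibitem{OA} OpenAI, The Gaussian free field limit of the balanced six-vertex model with variance multiplier $1/\arcsin(c/2)$, preprint, github.com/openai/math, 2026.
\bibitem{Petrov} L. Petrov, Asymptotics of uniformly random lozenge tilings of polygons. Gaussian free field, \emph{Ann. Probab.} 43 (2015).
\bibitem{Savin} O. Savin, Small perturbation solutions for elliptic equations, \emph{Comm. Partial Differential Equations} 32 (2007).
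\bibitem{Sheffield} S. Sheffield, Random surfaces, \emph{Ast\'erisque} 304 (2005).
\end{thebibliography}
\end{document}
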